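\documentclass[aps,pra,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\tO}{\tilde O}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ay}{\langle y\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Exponentially Long Vortex Lifetime in Trapped Bose Condensates
without Rotational Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a single vortex in a two-dimensional Bose condensate at zero
temperature, confined by an analytic trap that need not have any symmetry.
Working with the full Gross-Pitaevskii equation at strong coupling $\gamma$,
we construct a state in which the vortex circulates along a prescribed
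equipotential, and prove that this motion lasts for a time at least
$\exp(c\sqrt\gamma/\ln\gamma)$. The exponent is proportional to the ratio of
the trap frequency to the precession frequency.

We also show that the motion tolerates small errors in the initial state. For
such states the bound supersedes the power-law estimates for decay by phonon
emission and by trap deformation. In particular, a fixed deformation sets no
upper limit on the coupling at which a vortex is long-lived.
\end{abstract}

\maketitle

\section{Introduction}

A vortex in a nonrotating Bose condensate lowers its energy by moving toward
the edge of the cloud, so how long it stays inside is a dynamical question. At
finite temperature the answer is set by friction with the thermal cloud
\cite{fedichev}. This article concerns zero temperature, where the vortex can
lose energy only by producing sound. We treat a two-dimensional cloud whose
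radius $R$ is large compared with the healing length $\xi_0$.

Lundh and Ao \cite{lundh} gave two lower estimates of the lifetime, in terms of
the trap frequency $\omega_t$ and the coupling $\gamma$, the scattering length
times the number of particles per unit length. The radiation formula for an
infinite fluid gave $\omega_t\tau_p\sim\gamma^{3/2}/\ln\gamma$. The torque from
a relative deformation $\epsilon_M$ of the trap gave
$\omega_t\tau_M\sim1/(\epsilon_M\sqrt\gamma)$, which decreases with $\gamma$.
Together these ensure a long life only in a window of couplings.

Those authors noted that the precession is slower than any phonon, so that
their estimates are pessimistic. The same frequency mismatch is invoked in
Refs.~\cite{review,araya}, and simulations show that sound emitted in a
harmonic trap is reabsorbed \cite{parker}. The mismatch does not settle the
matter, since high harmonics of the orbit reach the phonon band and a moving
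vortex can amplify phonons parametrically. In a symmetric trap one can use
conservation of angular momentum, as in the proof of orbital stability for
slightly displaced vortices \cite{pk}. For a general trap, the strongest
rigorous result known to us is that of Jerrard and Smets \cite{js}. They
justified the precession law \cite{rp,sf} for a wide class of initial states,
over a number of revolutions at most of order $\ln\ln(R/\xi_0)$. For vortices
in a uniform fluid, expansions to all orders have been constructed on finite
time intervals \cite{djm}.

Here we prove, for suitably prepared states, that the number of revolutions is
exponentially large in $(R/\xi_0)/\ln(R/\xi_0)$. The underlying idea is that of
exponentially accurate averaging and adiabatic invariance
\cite{neishtadt,bgg,nenciu}, which has been developed for Hamiltonian slow
manifolds in Refs.~\cite{kw,burby}. Two things must be added. We need
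estimates that are uniform both at the vortex core and at the edge of the
cloud, where the speed of sound vanishes. We also need to control infinitely
many phonon modes whose frequencies vary along the orbit.

Section~\ref{model} states the model and the result. In Secs.~\ref{trial} and
\ref{energy} we introduce coordinates for the states near a vortex and expand
the energy in them. The orbit is constructed in Sec.~\ref{motion}, and the
growth of phonons is bounded in Sec.~\ref{phonons}. The lifetime follows in
Sec.~\ref{lifetime}. Section~\ref{broken} applies the result to a deformed
harmonic trap, and Sec.~\ref{conclusions} discusses its scope.

\section{A vortex in an asymmetric trap}
\label{model}

Let $m_0$ be the particle mass and $\mu$ the chemical potential. With lengths
in units of $R$ and time in units of $2m_0R^2/\hbar$, the Gross-Pitaevskii
equation in a potential $V$ is
\begin{equation}
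 i\partial_t\psi=E'(\psi)=-\nabla^2\psi+\ep^{-2}(|\psi|^2-\rho)\psi,
 \qquad \rho=1-V/\mu,\qquad \ep=\xi_0/R .
\label{gp}
\end{equation}
In an isotropic harmonic trap $\ep=1/(4\sqrt\gamma)$, and the trap frequency
is $2/\ep$ in these units. We put $\Lambda=\ln(1/\ep)$. The conserved
quantities and the symplectic form are
\[
 E=\int\frac{|\nabla\psi|^2}{2}+\frac{|\psi|^4-2\rho|\psi|^2}{4\ep^2},\qquad
 N=\int|\psi|^2,\qquad \sigma(g_1,g_2)=\langle ig_1,g_2\rangle,
\]
where $\langle g_1,g_2\rangle=\re\int\bar g_1g_2$. The energy space $\Sigma$
has the norm $\|g\|_\Sigma^2=\int|\nabla g|^2+(1+|x|^2)|g|^2$, and $\Sigma^*$
is its dual.

We assume that $\rho$ is smooth, with bounded derivatives of order two and
higher, and that $\rho\le-c|x|^2$ at large distances. The Thomas-Fermi cloud
$D=\{\rho>0\}$ is assumed convex, with $\rho$ real analytic in $D$ and
$\nabla\rho\neq0$ wherever $\rho=0$. Let $\Gamma$ be any closed equipotential
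curve $\rho=\rho_*>0$ on which $\nabla\rho\ne0$.

{\it Result.} There are positive constants $c$ and $C$, depending on $\rho$ and
$\Gamma$, such that for all sufficiently small $\ep$ there is a wave function
$\psi_*(x,t)$, periodic in time up to a phase, with the following properties.

(i) It contains a single vortex. On compact subsets of $D$,
$|\psi_*|/\sqrt\rho=f_1(\sqrt{\rho(a)}\,|x-a|/\ep)+o(1)$, where $f_1$ is the
standard vortex profile, and the phase winds once around the core. The position
$a(t)$ circulates along $\Gamma$ according to
\begin{equation}
 \rho(a)=\rho_*+O(1/\Lambda),\qquad
 \dot a=\frac{\Lambda}{\rho}\,(\partial_2\rho,-\partial_1\rho)+O(1).
\label{law}
\end{equation}

(ii) If $\exp(-c/\ep\Lambda)\le\delta\le\ep^C$, every solution of
Eq.~(\ref{gp}) with $\|\psi(0)-\psi_*(0)\|_\Sigma\le\delta$ satisfies
\begin{equation}
 \|\psi(t)-\psi_*(t)\|_\Sigma\le\delta^{1/2}\qquad
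 \text{for }0\le t\le\delta^{-c}.
\label{main}
\end{equation}

The smallest allowed $\delta$ gives the exponential lifetime.

In the derivation, $c$, $C$ and the constants in $O(\cdot)$ are independent of
$\ep$ and may change from line to line. The symbols $\lesssim$ and $\tO$ allow
in addition a factor $C_\nu\ep^{-\nu}$ with $\nu>0$ arbitrarily small. A
quantity is called {\it moderate} if it is bounded by a fixed power of $1/\ep$,
and {\it negligible} if it is bounded by $\delta_0=\exp(-c/\ep\Lambda)$ for
some $c>0$. The $L^p$ norm is written $\|\cdot\|_p$.

\section{Trial wave function}
\label{trial}

Let $\eta_0$ be the positive minimizer of $E$. Its edge has the thickness
$\ell=\ep^{2/3}$. With $d=|\rho|+\ell$ and $D_\ell=\{\rho>-\ell\}$,
\begin{equation}
 cd\le\eta_0^2\le Cd\ \text{ in }D_\ell,\qquad
 |\eta_0^2-\rho|\le \frac{C\ep^2}{d^2}\ \text{ in }D,\qquad
 \eta_0^2\le C\ell\,e^{-c\,{\rm dist}(x,D)/\ell}\ \text{ outside }D.
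\label{ground}
\end{equation}
Finer estimates are given in Ref.~\cite{ks}; these follow by comparison. On a
ball of radius $\ell$ about $x_0$, the function
$(\max\rho_+)^{1/2}+C\ep\ell/(\ell^2-|x-x_0|^2)$ is a supersolution, which
gives the upper bound. The decay follows from
$\nabla^2\eta_0\ge\ell^{-2}\eta_0$ outside $D_\ell$. Where $\rho\gg\ell$, the
lowest Dirichlet mode of a ball of radius $cd$, with any amplitude up to
$c\sqrt d$, is a subsolution, and Harnack's inequality carries the lower bound
across the edge. On the same ball, the middle bound follows from the maximum
principle for
$[-\ep^2\nabla^2+\eta_0(\eta_0+\sqrt\rho)](\eta_0-\sqrt\rho)
=\ep^2\nabla^2\sqrt\rho$.

We write the vortex position as an analytic function $a(r,s)$, $2\pi$-periodic
in $s$, such that $\rho(a)=\rho_*+r$ and $a_s\times a_r>0$. The parameters may
be complex, with $|r|$ and $|\im s|$ below a small constant. We place the
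origin in $D$ and use a coordinate $y$ that follows the core but leaves the
edge at rest,
\begin{equation}
 x=\Phi_a(y)=y+\chi(y)\left[a+\left(\sqrt{\rho_*/\rho(a)}-1\right)y\right].
\end{equation}
Here $\chi$ is a smooth decreasing function of the Minkowski functional
$|y|_D$, equal to one near the origin and to zero near $\partial D$, with slope
less than $1/\max_\Gamma|a|_D$. Convexity gives $1+a\cdot\nabla\chi>0$ on
$\Gamma$, so $\Phi_a$ is a diffeomorphism for real $a$ near $\Gamma$.

Let $K\subset D$ be a compact neighborhood of the support of $\chi$. Using a
fixed cutoff, we define $\eta$ to be $\sqrt\rho$ on $K$ and $\eta_0$ near and
beyond $\partial D$. It still obeys (\ref{ground}). In the transition zone
$\eta_0-\sqrt\rho$ is $O(\ep^2)$ and has a bounded Laplacian. Hence
$E'(\eta)=W\eta$, where $W$ is bounded, is compactly supported in $D$, and
equals $-\nabla^2\sqrt\rho/\sqrt\rho$ on $K$. For
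$\psi=\eta\,(e^{i\Theta}U)\circ\Phi_a^{-1}$ with $\Theta$ real, the
Lassoued-Mironescu identity \cite{lm} gives, for $\cE=E(\psi)-E(\eta)$,
\begin{equation}
 \cE=\int dy\left[\tfrac12G(\nabla U,\nabla U)+G(\nabla\Theta,\im\bar U\nabla U)
 +\tfrac12|U|^2G(\nabla\Theta,\nabla\Theta)
 +\frac{b(|U|^2-1)^2}{4\ep^2}+\frac q2(|U|^2-1)\right].
\label{ener}
\end{equation}
The coefficients are $m=(\eta^2\circ\Phi_a)\det D\Phi_a$,
$G=m(D\Phi_a^TD\Phi_a)^{-1}$, $b=m\,\eta^2\circ\Phi_a$ and
$q=m\,W\circ\Phi_a$, with $G$ read as a symmetric bilinear form. They are
analytic in $a$ and independent of $a$ outside $K$. Near the origin,
$G=\rho(a)+O(|y|)$ and $b=\rho_*\rho(a)+O(|y|)$.

The core is therefore described by the fixed function $v=f\,(y_1+iy_2)/|y|$,
with $f=f_1(\sqrt{\rho_*}|y|/\ep)$, which solves
$\nabla^2v=\rho_*\ep^{-2}(f^2-1)v$. Its current $j=\im\bar v\nabla v$ is
divergence free. With $\ay=|y|+\ep$, the standard profile satisfies
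$1-f^2\le C\ep^2\ay^{-2}$, $|\nabla f|\le C\ep^2\ay^{-3}$ and
$|\nabla v|^2+|\nabla j|\le C\ay^{-2}$.

The density gradient and the boundary modify the flow by a potential part
$A=\nabla\vp$. Let $G_0$ be $G$ with $\eta^2$ replaced by $\rho$. We define
$\vp$, of zero mean, by
\begin{equation}
 \int_DG_0(j+A,\nabla\beta)=0\quad\text{whenever }\int_D\rho|\nabla\beta|^2<\infty.
\label{backflow}
\end{equation}
The field $G_0j$ differs by $O(\rho)$ from a compactly supported,
divergence-free field. The Lax-Milgram lemma thus gives a solution, analytic in
$a$, with $\int\rho|A|^2\le C$. Since $|\nabla\cdot G_0j|\le C/\ay$, interior
$W^{2,p}$ estimates with $p$ slightly above 2 give $|A|\lesssim1$ on compact
subsets of $D$.

At the edge we use Theorem 2.3 of Ref.~\cite{bm}: if
$\nabla\cdot(\rho\mathbf v)=0$ in $D$ and $\rho\mathbf v\cdot\mathbf n=0$ on
$\partial D$, then
$\|\mathbf v\|_\infty\le C_p(\|\nabla\times\mathbf v\|_p+\|\rho\mathbf v\|_2)$
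for $p>2$. We apply it after cutting off the stream function of $G_0(j+A)$ to a
collar of $\partial D$, and obtain $|\vp|+|A|\lesssim1$ in all of $D$. A fixed
linear Lipschitz extension defines $\vp$ outside. By Cauchy's inequality the
same bounds hold for $\partial_a\vp$.

The remaining degrees of freedom form a field $u$, with $\eta u\in\Sigma$. Away
from the origin we write $u/v=z=\alpha+i\beta$, so that $\alpha$ and $\beta$
are the amplitude and phase fluctuations. The space $X$ of such fields is given
the norm
\begin{equation}
 \|u\|^2=\int_{|y|<2\ep}\left(|\nabla u|^2+\ep^{-2}|u|^2\right)
 +\int_{|y|>\ep}\eta^2\left(|\nabla z|^2+\ep^{-2}\eta^2\alpha^2\right).
\end{equation}
With $\rho_-=\max(-\rho,0)$ we have
\begin{gather}
 \int_{D_\ell}\left(d^{-1}+\ay^{-2}\right)|u|^2\lesssim\|u\|^2,
\label{hardy}\\
 \int|\nabla(\eta u)|^2+\eta^2\left[|\nabla u|^2+\frac{|u|^2}{d}
 +\frac{\rho_-|u|^2}{\ep^2}+\frac{d\,(\re\bar vu)^2}{\ep^2}\right]\lesssim\|u\|^2.
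\label{weights}
\end{gather}
To obtain (\ref{hardy}), integrate $\nabla z$ along rays starting in the core
and use the Schwarz inequality. The radial integrals of $1/(|y|\eta^2)$ and of
$|y|(d^{-1}+\ay^{-2})$ within $D_\ell$ are both $O(\Lambda)$. For
(\ref{weights}), let $\chi_\ep$ be a radial cutoff rising from 0 at $|y|=\ep$
to 1 at $|y|=2\ep$. Apply to $\chi_\ep z$ the identity
\[
 \int\eta^2|\nabla z|^2=\int|\nabla(\eta z)|^2+\int\eta\,\nabla^2\eta\,|z|^2 .
\]
The ratio $\nabla^2\eta/\eta$ is at least $-C/d^2$ in $D$ and at least
$\rho_-/\ep^2$ outside. This and (\ref{hardy}) bound the terms with
$\nabla(\eta u)$ and $\rho_-$. The others follow from $cd\le\eta^2\le Cd$ in
$D_\ell$ and $\ell\le\rho_-\le d\le2\rho_-$ outside it.

A slowly varying phase added linearly to $v$ would change the density at second
order, at too high a cost in energy. We therefore exponentiate the smooth part
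of the phase, in the spirit of the decomposition used in
Refs.~\cite{gerard,gps}. Let $\vt=Pu$ be $\beta$ mollified on the scale $\ell$
and multiplied by a cutoff. The cutoff vanishes outside $D$ and within $2\ell$
of the origin or of $\partial D$, and equals one at points of $D$ more than
$3\ell$ from both. Our trial function is
\begin{equation}
 \Psi(a,u)=\eta\,(e^{i\Theta}U)\circ\Phi_a^{-1},\qquad
 \Theta=\vp+\vt,\qquad U=v+h,\qquad h=u-iv\vt .
\label{ansatz}
\end{equation}
Its two parts satisfy
\begin{equation}
 \|\eta\nabla\vt\|_2+\|\eta\vt\|_\infty+\ell^{3/2}\|\nabla\vt\|_\infty+\|h\|
 +\ell^{-1}\|\eta h\|_2+\ell^{-1/2}\|\eta h\|_4\lesssim\|u\| .
\label{split}
\end{equation}
Indeed, $\eta$ varies by a bounded factor on each ball used in the
mollification, and $\eta\ge c\sqrt\ell$ there. This gives the bounds on
$\nabla\vt$ and $\|h\|$, with (\ref{hardy}) controlling the derivative of the
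cutoff. The bound on $\eta\vt$ follows from the embedding of $H^1$ in $L^p$ for
large $p$. The bound on $\|\eta h\|_2$ follows from Poincar\'e's inequality on
these balls, and from (\ref{hardy}), (\ref{weights}) and $\ep^2=\ell^3$ for
the amplitude part and the regions cut off. The last bound follows from
$\|g\|_4^2\le C\|g\|_2\|\nabla g\|_2$.

Since the position and overall phase are separate variables, we restrict $u$ to
the subspace $X_0$ on which the three functionals
\[
 l_k(u)=\ep^{-2}\int\chi_c\re(\bar v_ku),\qquad
 v_k\in\{iv,\ \ep\partial_1v,\ \ep\partial_2v\},
\]
vanish, as in Ref.~\cite{gps}. Here $\chi_c\ge0$ is a smooth radial bump of
radius $\ep$ and height one.

\section{Energy and symplectic form}
\label{energy}

We work in the ball $\|u\|\le C\ep^{1/2}$. The quantities estimated here are
polynomials in $\re u$ and $\im u$ with coefficients analytic in $a$, and the
estimates remain valid when all these variables are complex. We may thus
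differentiate the estimates by Cauchy's inequality, shrinking the domain a
finite number of times.

At zeroth order in $u$, the first term of (\ref{ener}) is
$\pi\rho(a)\Lambda+O(1)$. The others are $O(1)$ by the bounds on $A$ and the
remark following (\ref{backflow}). We call the sum $\cE_0(a)$.

At first order $\Psi$ changes as though $U=v+u$ and $\Theta=\vp$. Since $v$
solves the equation with the coefficients frozen at $y=0$, the core part
$(1-\chi_\ep)u$ contributes $\tO(\ep)\|u\|$. For the rest, with $\chi_\ep z$
again written $\alpha+i\beta$ and $\mathbf v=j/f^2+A$, the variation is
\[
 \int G(\nabla f,\nabla(f\alpha))
 +f^2\alpha\left[G(\mathbf v,\mathbf v)+b\ep^{-2}(f^2-1)+q\right]
 +\int G(j+f^2A,\nabla\beta).
\]
From the first integral we subtract the frozen equation, localized by a fixed
cutoff. By (\ref{weights}), what remains is
\[
 \lesssim\int\eta^2\left[\ep^2\ay^{-2}|\nabla\alpha|+(1+\ay^{-1})|\alpha|\right]
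 \lesssim\ep\|u\| .
\]
By (\ref{backflow}) and (\ref{ground}), the second integral is
$\lesssim(\|(\eta^2-\rho_+)/\eta\|_2+\|1-f^2\|_2)\|u\|\lesssim\ep^{2/3}\|u\|$.

By (\ref{split}), the cubic and quartic terms are bounded by
\begin{gather*}
 \ep^{-2}\|\eta^2\re\bar vh\|_2\|\eta h\|_4^2+\|\nabla\vt\|_\infty\|\eta h\|_2
 \left(\|\eta\nabla h\|_2+\|\eta\nabla\vt\|_2+\|\eta h\|_2\right)
 \lesssim\ep^{-1/3}\|u\|^3,\\
 \ep^{-2}\|\eta h\|_4^4+\|\nabla\vt\|_\infty^2\|\eta h\|_2^2
 \lesssim\ep^{-2/3}\|u\|^4 .
\end{gather*}

We turn to the second variation. Every term containing $A$ or $q$ has an
undifferentiated factor $h$, and is $\tO(\ell)\|u\|^2$. For the other terms we
use a partition of unity, with $\chi_1$ equal to one for $|y|<\ep^{1/2}$ and to
zero for $|y|>2\ep^{1/2}$. In the outer region, the terms containing $\nabla v$
or $1-f^2$ are $\tO(\ell/\ep^{1/2})\|u\|^2$. In the inner region, freezing the
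coefficients costs $\tO(\ep^{1/2})\|u\|^2$ and leaves $\rho(a)$ times the
density
\[
 \mathsf e=|\nabla h|^2+\frac{\rho_*}{\ep^2}\left[(f^2-1)|h|^2+2(\re\bar vh)^2\right]
 +2\nabla\vt\cdot\im(\bar v\nabla h+\bar h\nabla v)+f^2|\nabla\vt|^2 .
\]
The equation for $v$, together with $z=h/v+i\vt$, gives for $y\ne0$
\begin{equation}
 \mathsf e=f^2|\nabla z|^2+4\alpha\,j\cdot\nabla\beta
 +\frac{2\rho_*}{\ep^2}f^4\alpha^2+\nabla\cdot\Xi,\qquad
 \Xi=f\nabla f\left|\frac hv\right|^2-2j\,\re\frac hv\,\im\frac hv .
\label{density}
\end{equation}
As $\vt$ vanishes near the core, $\mathsf e_0=\mathsf e-\nabla\cdot(\chi_\ep\Xi)$
is a local quadratic expression in $u$ that does not involve $P$. Replacing
$\mathsf e$ by $\mathsf e_0$ costs
$|\int\nabla\chi_1\cdot\Xi|\lesssim\ep^{-1}\ell^2\|u\|^2$. Collecting all
orders, we have in the ball
\begin{gather}
 \cE=\cE_0(a)+\tfrac12Q_a(u)+\tO(\ep^{7/6}),\qquad
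 \cE_0=\pi\rho(a)\Lambda+O(1),
\label{expansion}\\
 Q_a(u)=\rho(a)\int\chi_1\mathsf e_0
 +\int(1-\chi_1)\left[G(\nabla z,\nabla z)+2b\ep^{-2}\alpha^2\right].\nonumber
\end{gather}

Clearly $|Q_a(u)|\le C\|u\|^2$. We now show that for real $a$
\begin{equation}
 Q_a(u)\ge c\|u\|^2\qquad\text{for }u\in X_0.
\label{coercive}
\end{equation}
We need the theorem of del Pino, Felmer and Kowalczyk \cite{dfk}. It states
that the second variation of the energy of a unit vortex in the uniform plane
is nonnegative on fields with
$\int|\nabla u|^2+(1-f^2)|u|^2+(\re\bar vu)^2<\infty$, and vanishes there only
on the span of $\partial_1v$ and $\partial_2v$. Consider a field with only
$\nabla z$ and $\alpha$ square integrable at infinity. The angular mean of $z$
decouples from the rest in $\int\mathsf e_0$. The rest belongs to the class
just mentioned, by Poincar\'e's inequality on circles. The mean contributes
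$\int f^2|\nabla z|^2+2\rho_*\ep^{-2}f^4\alpha^2$. Hence
$\int\mathsf e_0\ge0$, with equality only on the span of the three $v_k$.

Suppose that (\ref{coercive}) fails along a sequence with $\ep\to0$ and
$\|u\|=1$. Since $|j|\le1/|y|$, the integrand of $Q_a$ dominates that of
$\|u\|^2$ outside a disk of radius $C\ep$. Rescale $y$ by $\ep$ and take a weak
limit in $H^1_{\rm loc}$. Lower semicontinuity gives $\int\mathsf e_0\le0$ for
the limit, which is then zero because of the conditions $l_k=0$. The rescaled
fields thus tend to zero in $L^2_{\rm loc}$, and inside the disk only the
positive gradient terms survive. It follows that $Q_a(u)\ge c-o(1)$, a
contradiction.

Next we need the symplectic form. Write a variation of $\Psi$ as
$\eta\,(e^{i\Theta}\xi)\circ\Phi_a^{-1}$, so that
$\sigma=\int m\im\bar\xi_1\xi_2$. A variation $u_1$ of $u$ gives
$\xi=u_1+ihPu_1$. A variation of $a$ gives $\xi^0+\xi^1$, where
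\[
 \xi^0=iv(\partial_a\vp-Y\cdot A)-Y\cdot\nabla v,\qquad
 \xi^1=ih(\partial_a\vp-Y\cdot\nabla\Theta)-iv\,Y\cdot\nabla\vt-Y\cdot\nabla h,
\]
and $Y=(D\Phi_a)^{-1}\partial_a\Phi_a$ is supported in $K$. We have
$\|\eta\xi^0\|_2\lesssim1$ and $\|\eta\xi^1\|_2\lesssim\ep^{1/2}$. Denoting
partial derivatives by subscripts, we claim that
\begin{gather}
 \sigma(\Psi_s,\Psi_r)=\pi\rho(a)\,a_s\times a_r+\tO(\ep^{1/2}),\qquad
 |\sigma(\Psi_a,\Psi_uu_1)|\lesssim\ep^{2/3}\|u_1\|,
\label{sympl1}\\
 |\sigma(\Psi_uu_1,\Psi_uu_2)|\le C\ep\|u_1\|\|u_2\|
 \quad\text{if both variations preserve }N.
\label{sympl2}
\end{gather}
The first relation follows from $\int\im\partial_1\bar v\,\partial_2v=\pi$.
The other products of two $\xi^0$ terms are $\tO(\ep)$, since $\int|\nabla f|$
is $O(\ep)$ and so is the first moment of this Jacobian.

For the second relation, the part of $\xi^0$ along $iv$ is $\tO(1+\ay^{-1})$
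and pairs with $\alpha_1$. The part along $v$ is $O(\ep^2\ay^{-3})$ and pairs
with $\beta_1$. Both give $\tO(\ep)$. The three terms of $\xi^1$ pair with
$u_1$ to give $\tO(\ep^{2/3})$, $\tO(\ep^{3/2})$ and, after integration by
parts, $\tO(\ep^{7/6})$. Finally
$\|\eta hPu_1\|_2\lesssim\ep^{5/6}\|u_1\|$.

In (\ref{sympl2}) we may add any multiple of $i\Psi$ to either variation,
because $\sigma(i\Psi,\cdot)=-\frac12dN$. We use this to subtract from $\beta$
its mean $\beta_{\rm av}$ over $D_\ell\cap\{|y|>\ep\}$. In that region the
Hardy and Poincar\'e inequalities give
$\|\beta-\beta_{\rm av}\|_2\le C\|\eta\nabla\beta\|_2$, with no logarithmic
loss. Since $\|\eta^2\alpha\|_2\le\ep\|u\|$, the main term
$\int mf^2(\alpha_1\beta_2-\alpha_2\beta_1)$ is $O(\ep)$. By (\ref{hardy}),
(\ref{weights}) and (\ref{split}), the core, the exterior of $D_\ell$ and the
terms containing $h$ contribute $\tO(\ep^2)$, $\tO(\ep^{4/3})$ and
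$\tO(\ep^{7/6})$.

Equations (\ref{coercive}) and (\ref{sympl2}) express the phonon gap, of order
$1/\ep$. We also note that (\ref{split}) gives
$\|hPu_1\|\lesssim\ep^{-1/3}\|u\|\|u_1\|$. For real arguments, $\Psi_u$ is
therefore an isomorphism from $X$ onto $\Sigma$, and both it and its inverse
are moderate.

\section{Periodic motion}
\label{motion}

We fix the conserved quantities at $N=\int\eta^2$ and $\cE=\pi\rho_*\Lambda$,
and use $s$ as the time variable. The condition on $N$ reads
\[
 \ep^{-1}\int m(|U|^2-1)=n_a(u)+\tO(\ep)=0,\qquad
 n_a(u)=2\ep^{-1}\int m\re\bar vu,
\]
where $|n_a(u)|\le C\|u\|$. Take $u_0=\ep\chi_0v$, with $\chi_0\ge0$ a fixed
bump in $K$ away from the origin. Then $\|u_0\|$ and $|n_a(u_0)|$ are bounded
above and below. Let $w$ be the component of $u$ in $X_1$, the orthogonal
complement of $u_0$ in $X_0$. The condition determines $u=\Pi_aw+\tO(\ep)$
analytically, where $\Pi_a$ projects along $u_0$ onto the kernel of $n_a$. The
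estimates of Sec.~\ref{energy} hold in the variables $(r,s,w)$, with
$Q_a(\Pi_aw)$ in place of $Q_a(u)$. The subscripts $r,s,w$ now refer to these
variables.

Since $\cE_r=\pi\Lambda+O(1)$, the condition on $\cE$ determines an analytic
function $r(s,w)=O(1/\Lambda)$, with $\partial_wr=-\cE_w/\cE_r=O(\ep^{1/2})$.
We write $\partial_s\Psi$ and $T=\partial_w\Psi$ for the derivatives after this
substitution, and a prime on a function of $s$ for $d/ds$. The flow runs along
the null direction of $\sigma$, that is, $\sigma(\partial_s\Psi+Tw',T\tilde w)=0$
for all $\tilde w\in X_1$. Identifying forms with operators on $X_1$, we write
this as
\begin{equation}
 S(s,w)\,w'=B(s,w),\qquad S=\Lambda\sigma(T\cdot,T\cdot),\qquad
 B=-\Lambda\sigma(\partial_s\Psi,T\cdot).
\label{reduced}
\end{equation}
By (\ref{expansion})--(\ref{sympl2}), for $\|w\|\le\ep^{1/2}$,
\begin{equation}
 \|S\|\le C\ep\Lambda,\qquad
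 B=\frac{\Lambda\sigma(\Psi_s,\Psi_r)}{\cE_r}\,\cE_w+\tO(\ep^{2/3})
 =Q(s)w+\tO(\ep^{2/3}).
\label{SB}
\end{equation}
Here $Q(s)$ is symmetric, analytic and bounded, and $Q\ge c$ for real $s$. It
thus has a bounded inverse in a strip $|\im s|<2\kappa$, with $\kappa$
independent of $\ep$.

Only harmonics of order $1/\ep\Lambda$ or higher can resonate with a phonon. We
therefore put $M=c/\ep\Lambda$, with $c$ small, and replace $d/ds$ by a
truncated derivative $\partial_M$. This multiplies the $n$th Fourier
coefficient by $in$ times a smooth cutoff, equal to one for $|n|\le M$ and to
zero for $|n|\ge2M$. Its norm is at most $CM$ on bounded periodic analytic
functions in the strip. Consider on that space the map
\[
 w\mapsto Q^{-1}\left[S(s,w)\,\partial_Mw-B(s,w)+Qw\right].
\]
By (\ref{SB}) it sends the ball of radius $\ep^{1/2}$ into one whose radius is
smaller by a factor $Cc+o(1)$. Being analytic, it is a contraction on the ball
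of half the radius. Its fixed point $w_*(s)$ is real for real $s$ and satisfies
$\|w_*\|\lesssim\ep^{2/3}$. By analyticity, $w_*'-\partial_Mw_*$ is
$O(Me^{-2\kappa M})$ on the real axis, and hence negligible.

We must translate this back into Eq.~(\ref{gp}). For real $s$, let
\[
 \Psi_*(s)=\Psi(s,w_*(s)),\qquad Z=\partial_s\Psi+T\partial_Mw_*,\qquad
 \Omega=\cE_r/\sigma(Z,\Psi_r).
\]
So far $Z$ and $\Psi_r$ are known only to lie in $L^2$. The fixed-point
equation says that $\sigma(Z,T\cdot)=0$, or equivalently
$\Omega\sigma(Z,\Psi_w\cdot)=\cE_w$. There is thus a real multiplier $\nu(s)$,
determined by the direction $u_0$, such that
\begin{equation}
 i\Omega Z-E'(\Psi_*)-\nu\Psi_*
\label{defect}
\end{equation}
annihilates $\Psi_uX_0$. Both $\Omega$ and $\nu$ are analytic and moderate.
Because $P$ vanishes near the core, $\Psi_uX_0$ is the common kernel of the
three functionals
\[
 l_k^s(g)=l_k\left(e^{-i\vp}(g/\eta)\circ\Phi_a\right).
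\]
These are represented by compactly supported functions that are moderate in
$H^2$ and Lipschitz in $s$ with values in $L^2$.

The expression (\ref{defect}) is a combination of the $l_k^s$, so
$E'(\Psi_*)\in L^2$. Elliptic regularity gives $\Psi_*\in H^2$, and then
$\Psi_r$ and $Z$ belong to $\Sigma$. We may now test (\ref{defect}) against
$i\Psi_*$, $\Psi_r$ and $Z$. All three pairings vanish, by the conditions on
$N$ and $\cE$, the definition of $\Omega$, and the antisymmetry of $\sigma$.
The matrix of the $l_k^s$ on $i\Psi_*$, $\ep\Psi_r$ and $\ep Z$ is invertible,
since in the core these vectors are close to independent combinations of the
$v_k$. Hence (\ref{defect}) is zero, and
\begin{equation}
 i\Omega\Psi_*'=E'(\Psi_*)+\nu\Psi_*+\cR,\qquad
 \cR=i\Omega T(w_*'-\partial_Mw_*).
\label{approx}
\end{equation}
The vanishing of (\ref{defect}) makes $E'(\Psi_*)$ moderate in $L^2$. Thus
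$\Psi_*$ is moderate in $H^2$, while $\Psi_r$, $\Psi_*'$, $Z$ and $T$ are
moderate with values in $\Sigma$. It follows that $\Psi_r$ and $T$ have
moderate Lipschitz constants in $s$ with values in $L^2$, and that $\cR$ is
negligible in $\Sigma$.

We define $\psi_*=\exp(i\int\nu\,dt)\,\Psi_*(s(t))$, with $\dot s=\Omega$.
Equations (\ref{expansion}) and (\ref{sympl1}) give
$\Omega=\Lambda/[\rho(a)\,a_s\times a_r]+O(1)$, which together with
$r,r'=O(1/\Lambda)$ yields (\ref{law}). On compact subsets of $D$ the field $h$
is $\tO(\ep^{2/3})$ in $H^1$ and moderate in $H^2$. By interpolation it is
$\tO(\ep^{2/3})$ uniformly there. This proves (i).

\section{Phonons in the presence of a moving vortex}
\label{phonons}

Small deviations $g$ from the orbit, driven by a source $F$, obey
\begin{equation}
 i\Omega g'=Hg+F,\qquad H=E''(\Psi_*)+\nu .
\label{bdg}
\end{equation}
The phonon energy is not conserved, and a direct estimate would let it grow by
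a finite factor in every revolution. We use instead the adiabatic invariance of
the phonon number. As usual for the Bogoliubov equations, we regard $\re g$ and
$\im g$ as independent fields that may take complex values.

We consider solutions of Floquet type, for which $g$ and $F$ equal
$e^{i\omega_0s}$ times periodic functions. Here $\omega_0=n_0-i\lambda$, with
$0\le n_0<1$ and $\lambda>0$, and we put $\omega_n=\omega_0+n$. Norms in $s$
are taken over one period after the factor $e^{i\omega_0s}$ has been removed.

We first treat an equation in $X_1$,
\begin{equation}
 Sw'+\tfrac12S'w-\cQ w=J,
\label{linear}
\end{equation}
where $S(s)$ is antisymmetric and $\cQ(s)$ is symmetric. Both are periodic and
analytic for $|\im s|\le\kappa$, with $\|S\|\le C\ep\Lambda$ and
$\|\cQ\|\le C$, and $\cQ\ge c$ on the real axis. For
$w=\sum w_ne^{i\omega_ns}$ we shall prove that
\begin{equation}
 \lambda\sum_n\frac{\|w_n\|^2}{|\omega_n|}
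 \le C\left(\|J\|_{L^2}+\delta_0\|w\|_{L^2}\right)\|w\|_{L^2}.
\label{number}
\end{equation}
The sum, an energy divided by a frequency, represents the number of phonons.

In Fourier components, Eq.~(\ref{linear}) reads
\begin{equation}
 \sum_k\left[\tfrac12(\omega_n+\omega_k)(iS)_{n-k}-\cQ_{n-k}\right]w_k=J_n .
\label{fourier}
\end{equation}
The matrices $(iS)_{n-k}$ and $\cQ_{n-k}$ are Hermitian and decay as
$e^{-\kappa|n-k|}$. It suffices to consider finitely many nonzero $w_n$, since
the commutator with a smooth cutoff in $n$ tends strongly to zero as the cutoff
is removed.

Let $\zeta_n=\omega_n/|\omega_n|$. Multiply (\ref{fourier}) by $\bar\zeta_n$,
take the inner product with $w_n$, sum over $n$, and take the imaginary part.
The terms $\langle\cQ_{n-k}w_k,w_n\rangle$ and
$\langle(iS)_{n-k}w_k,w_n\rangle$ then have the coefficients
\[
 -\frac\lambda2\left(\frac1{|\omega_n|}+\frac1{|\omega_k|}\right)
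 -\frac{\re(\zeta_n-\zeta_k)}{2i}
 \qquad\text{and}\qquad
 \frac{(|\omega_n|-|\omega_k|)(1-\bar\zeta_n\zeta_k)}{4i}.
\]
In the first we replace the arithmetic mean by the geometric mean and use
$\cQ\ge c$. This gives
\begin{gather}
 c\lambda\sum_n\frac{\|w_n\|^2}{|\omega_n|}\le\|J\|_{L^2}\|w\|_{L^2}
 +C\sum_{n,k}e^{-\kappa|n-k|/2}\,\mathsf R_{nk}\|w_n\|\|w_k\|,
\label{comm}\\
 \mathsf R_{nk}=|\zeta_n-\zeta_k|
 +\lambda\left(|\omega_n|^{-1/2}-|\omega_k|^{-1/2}\right)^2\le3 .\nonumber
\end{gather}
The sine of the angle between $\omega_n$ and $\omega_k$ is
$\lambda|n-k|/|\omega_n\omega_k|$. If the angle is acute and both moduli exceed
one, we therefore have
\[
 \mathsf R_{nk}\le C\lambda|n-k|^2/|\omega_n\omega_k| .
\]
For $\lambda\ge1$ this holds also for obtuse angles, where $|n-k|$ exceeds both
moduli. Terms obeying this bound are absorbed in the left side of (\ref{comm})
when both moduli exceed a large constant $n_1$. This proves (\ref{number}) for
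$\lambda\ge n_1$.

For $\lambda<n_1$ there remain the pairs in which one modulus is below $n_1$ or
the real parts have opposite signs. Their weight in (\ref{comm}) is at most
$Ce^{-\kappa(|n|+|k|)/2}$, so they involve essentially only frequencies inside
the gap. We bound them with an exponential weight, in the manner of
Ref.~\cite{ct}. Take the inner product of (\ref{fourier}) with
$e^{-2\kappa'|n|}w_n$ and sum over $|n|\le M$, with $\kappa'<\kappa/4$ a small
constant. Let $\mathsf W^2=\sum_{|n|\le M}e^{-2\kappa'|n|}\|w_n\|^2$. Among the
terms with $|k|\le M$, those containing $\cQ$ give at least
$(c-C\kappa')\mathsf W^2$ in magnitude, and those containing $S$ at most
$C\ep\Lambda M\,\mathsf W^2$. The terms with $|k|>M$ are at most
$Ce^{-\kappa'M}\mathsf W\|w\|_{L^2}$. Hence, if the constant in $M$ is small
enough,
\[
 \|w_n\|\le Ce^{\kappa'|n|}\left(\|J\|_{L^2}+e^{-\kappa'M}\|w\|_{L^2}\right)
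\]
for $|n|\le M$, and the same bound is trivial for $|n|>M$. Inserting it in the
remaining terms of (\ref{comm}) proves (\ref{number}).

We return to Eq.~(\ref{bdg}), with $\lambda$ at most moderate. We write
$\preceq$ for an inequality up to a factor $\ep^{-C}(1+\lambda^{-1})^C$, and
set
\[
 \mathsf G=\|g\|_{L^2\Sigma},\qquad
 \mathsf F=\|F\|_{L^2\Sigma}+\delta_0\mathsf G .
\]
Our aim is to show that $\mathsf G\preceq\mathsf F$.

There are two zero modes, $e_1=i\Psi_*$ and
$e_2=-iE'(\Psi_*)=\Omega Z+i\nu\Psi_*$. By (\ref{approx}) they solve the
homogeneous equation up to the errors $i\cR$ and $-E''(\Psi_*)i\cR$, which are
negligible in $\Sigma^*$. The quantities $I_j=\sigma(e_j,g)$ are the variations
of $-N/2$ and $E$. Their derivatives contain only these errors and $F$, so
\begin{equation}
 \|I_j\|_{L^2}+\|I_j'\|_{L^2}\preceq\mathsf F .
\label{invariants}
\end{equation}
Let $k_1$ and $k_2$ be the combinations of $\Psi_r$ and $\Psi_uu_0$ for which
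$\sigma(e_i,k_j)=\delta_{ij}$. Then
\begin{equation}
 g=c_1e_1+c_2e_2+I_1k_1+I_2k_2+Tw
\label{decomp}
\end{equation}
uniquely, with moderate bounds on the components. The $c_j$ are combinations of
the $l_k^s(g)$, and thus pairings of $g$ with $H^2$ functions. Differentiating
them with (\ref{bdg}) gives functionals that are moderate on $L^2$ and
negligible on the $e_i$. Therefore
\begin{equation}
 \|c_j\|_{L^2}+\|c_j'\|_{L^2}\preceq\|Tw\|_{L^2L^2}+\mathsf F .
\label{cj}
\end{equation}

Insert (\ref{decomp}) in (\ref{bdg}) and test with $T\tilde w$. The terms
containing $c_j'$ drop out, because $\sigma(e_j,T\cdot)=0$. What is left is
\begin{equation}
 \Lambda\left[\sigma((Tw)',T\tilde w)-\Omega^{-1}\langle HTw,T\tilde w\rangle\right]
 =\langle J,\tilde w\rangle_X,\qquad\|J\|_{L^2}\preceq\mathsf F .
\label{projected}
\end{equation}
Up to a negligible error, the left side is the linearization of
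(\ref{reduced}) about $w_*$. Indeed, that linearization is $\Lambda$ times
$\sigma((Tw)',T\tilde w)+\sigma(\Psi_*',\partial_w^2\Psi(w,\tilde w))$.
Moreover, $E+\nu N/2$ is independent of $w$, and expanding it to second order
gives
\[
 \langle HTw,T\tilde w\rangle
 =-\langle E'(\Psi_*)+\nu\Psi_*,\partial_w^2\Psi(w,\tilde w)\rangle
 =-\Omega\,\sigma(Z,\partial_w^2\Psi(w,\tilde w)).
\]
The expansion is legitimate because $\Psi_*\in H^2$, so that $\Psi$ is
differentiable at $w_*$ once in $\Sigma$ and twice in $L^2$, with moderate
bounds. Finally, $Z-\Psi_*'$ is negligible.

By (\ref{SB}) and Cauchy's inequality, the linearization of (\ref{reduced}) is
$Sw'-[Q+\tO(\ep^{1/6})]w$, with coefficients analytic in the strip. From
(\ref{projected}) we read off that the antisymmetric part of the coefficient of
$w$ is $S'/2$. Absorbing negligible terms in $J$, we arrive at
Eq.~(\ref{linear}) with $\cQ=Q+\tO(\ep^{1/6})$. Thus (\ref{number}) gives
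$\|w\|_{H^{-1}X}\preceq(\mathsf F\mathsf G)^{1/2}$, where $H^{-1}$ refers to
the variable $s$.

It remains to recover the energy norm. Since $T$ is Lipschitz,
$\|Tw\|_{H^{-1}L^2}\preceq(\mathsf F\mathsf G)^{1/2}$. On the other hand,
Eqs.~(\ref{bdg}) and (\ref{invariants})--(\ref{cj}) give
$\|Tw\|_{L^2\Sigma}+\|Tw\|_{H^1\Sigma^*}\preceq\mathsf F+\mathsf G$. We
interpolate first in $s$, and then between $\Sigma$ and $\Sigma^*$. With
(\ref{invariants}) and (\ref{cj}) the result is
\begin{equation}
 \|g\|_{L^2L^2}\preceq\mathsf F^{1/8}(\mathsf F+\mathsf G)^{7/8}.
\label{L2}
\end{equation}
In the laboratory frame the kinetic energy operator does not depend on $s$.
Thus $H'$ is a multiplication operator, and
$|\langle H'g,g\rangle|\le\ep^{-C}\|g\|_2\|g\|_\Sigma$. We also have
$\langle Hg,g\rangle\ge c\|g\|_\Sigma^2-\ep^{-C}\|g\|_2^2$, and
\[
 \langle Hg,g\rangle'=\langle H'g,g\rangle-2\Omega^{-1}\langle Hg,iF\rangle .
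\]
Integrating the last equation against $e^{-2\lambda s}$ over a period gives
$\mathsf G\preceq\|g\|_{L^2L^2}+\mathsf F$. With (\ref{L2}) this yields
$\mathsf G\preceq\mathsf F$. The term $\delta_0\mathsf G$ in $\mathsf F$ can be
absorbed when $\lambda\ge\lambda_*=e^{-c'M}$, with $c'$ sufficiently small. We
conclude that
\begin{equation}
 \|g\|_{L^2\Sigma}\preceq\|F\|_{L^2\Sigma}\qquad\text{for }\lambda\ge\lambda_* .
\label{resolvent}
\end{equation}

\section{Lifetime of the vortex}
\label{lifetime}

Let $\cU(s,s_0)$ be the propagator of Eq.~(\ref{bdg}) with $F=0$, acting on
$\Sigma$. Since $\Psi_*$ is moderate in $H^2$, Gronwall's inequality shows that
$\cU$ is moderate on intervals of length $\ep^C$. In particular, all growth
rates are at most moderate.

Suppose that the propagator over one period had a spectral radius of at least
$e^{2\pi\lambda_*}$. A point of its spectrum with maximal modulus is an
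approximate eigenvalue. It would provide solutions of Floquet type with
arbitrarily small $\|F\|/\|g\|$, in contradiction to (\ref{resolvent}). No
perturbation therefore grows at a rate exceeding $\lambda_*$.

Now let $\lambda_*\le\lambda\le1$, and let $g$ be the response to a source of
finite duration. Then $e^{-\lambda s}g$ is square integrable on the line. We
decompose it into Floquet components, apply (\ref{resolvent}) for each $n_0$,
and use Parseval's theorem. This gives (\ref{resolvent}) on the whole line with
the weight $e^{-\lambda s}$. Take $g$ to be $\cU(s,s_0)g_0$ switched on over an
interval of length $\ep^C$, and recover its value at $s$ from its mean square
over a preceding interval of that length. We obtain
$\|\cU(s,s_0)\|\preceq e^{\lambda(s-s_0)}$. The choice $\lambda=1/(1+s-s_0)$
gives
\begin{equation}
 \|\cU(s,s_0)\|\le\ep^{-C}(1+s-s_0)^C\qquad\text{for }0\le s-s_0\le e^{c'M}-1 .
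\label{propagator}
\end{equation}

For a solution of the full equation we write
$\psi=\exp(i\int\nu\,dt)(\Psi_*+g)$. Then $g$ obeys (\ref{bdg}), with $F$
consisting of $-\cR$ and of terms quadratic and cubic in $g$. We use the local
theory of the cubic equation in $\Sigma$, based on the Strichartz estimates for
potentials with bounded second derivatives \cite{cazenave}. After the rescaling
$x\to\ep^{1/2}x$, $t\to\ep t$, those estimates are uniform in $\ep$. The usual
contraction argument then applies on time steps of length $\ep^C$, starting
from $\|g\|_\Sigma\le1$. On each step, $g$ differs from its linear evolution by
at most $\ep^{-C}(\|g\|_\Sigma^2+\delta_0)$.

Let $\mathsf M(t)$ be the supremum of $\|g\|_\Sigma$ up to time $t$. Summing
over the steps with (\ref{propagator}), we find
\[
 \mathsf M\le\mathsf P\left(\delta+\delta_0+\mathsf M^2\right),\qquad
 \mathsf P=\ep^{-C}(1+t)^C,
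\]
as long as $\mathsf M\le1$ and (\ref{propagator}) applies. Choose the constants
in (ii) so that $\delta\ge\delta_0$, $\mathsf P\le\delta^{-1/3}$, and the range
in (\ref{propagator}) is respected for $t\le\delta^{-c}$. By continuity,
$\mathsf M\le3\mathsf P\delta\le\delta^{1/2}$ throughout this interval. This
proves (\ref{main}).

With the smallest allowed $\delta$, the vortex remains on its orbit for a time
at least $\exp(c/\ep\Lambda)$. Since $\gamma$ is proportional to $\ep^{-2}$,
our final result for the lifetime is
\begin{equation}
 \tau\ge\frac1{\omega_t}\exp\left(\frac{c\sqrt\gamma}{\ln\gamma}\right).
\label{final}
\end{equation}

\section{Deformed harmonic trap}
\label{broken}

As an example, take $\rho=1-(1+\epsilon_M)x_1^2-(1-\epsilon_M)x_2^2$, with any
fixed $|\epsilon_M|<1$. Every ellipse $\rho=\rho_*$ with $0<\rho_*<1$ is an
admissible orbit. By (\ref{law}) the precession frequency is, to leading order,
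\[
 \omega_p=\frac{2\Lambda\sqrt{1-\epsilon_M^2}}{\rho_*},
\]
in agreement with the known result \cite{sf}. For $\epsilon_M=0$ this is the
leading term of the frequency used in Ref.~\cite{lundh}. The trap frequencies
are of order $1/\ep$, so (\ref{final}) can be written
$\omega_t\tau\ge\exp(c\,\omega_t/\omega_p)$. Analytic irregularities may be
added to the potential, provided the assumptions of Sec.~\ref{model} still
hold. They need not decrease with $\gamma$.

The estimate $\tau_M$ assumes a torque that keeps its sign. Along our orbit the
angular momentum of $\psi_*$ is exactly periodic. By (\ref{main}), that of the
true solution differs from it by at most $\ep^{-C}\delta^{1/2}$. The torque
therefore returns, within each revolution, almost all the angular momentum that
it removes.

\section{Conclusions}
\label{conclusions}

We have shown that a vortex circulating in an analytic trap with a convex cloud
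can survive for a time exponentially long in $\sqrt\gamma/\ln\gamma$. The proof
is carried out in the full Gross-Pitaevskii equation and does not use angular
momentum. It includes the edge of the cloud and all resonances between phonons
and harmonics of the orbit. The bound exceeds $\tau_p$ by more than any power
of $\gamma$. It increases with $\gamma$ at fixed deformation, so the window of
couplings found in Ref.~\cite{lundh} has no upper end for these states.

The result has definite limits. It is asymptotic, and we have not evaluated
$c$, so it gives no number for a particular experiment. The constants depend on
the orbit, and a vortex at rest at the trap center is not covered. The initial
state must be prepared much more accurately than in Ref.~\cite{js}; an error
$\delta\le\ep^C$ above the exponential threshold gives only the bound
$\delta^{-c}$. Thermal and quantum fluctuations lie outside the model. Finally,
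the first harmonic of the orbit to reach the phonon band has an order
proportional to $\omega_t/\omega_p$, which makes the exponent in (\ref{final})
a natural one, but we have not proved a matching upper bound.

\begin{thebibliography}{99}
\bibitem{fedichev} P. O. Fedichev and G. V. Shlyapnikov, Phys. Rev. A {\bf 60},
R1779 (1999).
\bibitem{lundh} E. Lundh and P. Ao, Phys. Rev. A {\bf 61}, 063612 (2000);
cond-mat/9910233.
\bibitem{review} A. L. Fetter and A. A. Svidzinsky, J. Phys.: Condens. Matter
{\bf 13}, R135 (2001).
\bibitem{araya} I. Araya Day and C. W. J. Beenakker, arXiv:2612.36945.
\bibitem{parker} N. G. Parker, N. P. Proukakis, C. F. Barenghi, and C. S. Adams,
Phys. Rev. Lett. {\bf 92}, 160403 (2004).
\bibitem{pk} D. E. Pelinovsky and P. G. Kevrekidis, Appl. Math. Res. Express
{\bf 2013}, 127 (2013).
\bibitem{js} R. L. Jerrard and D. Smets, Ann. Sc. Norm. Super. Pisa Cl. Sci.
{\bf 14}, 729 (2015); arXiv:1301.5213.
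\bibitem{rp} B. Y. Rubinstein and L. M. Pismen, Physica D {\bf 78}, 1 (1994).
\bibitem{sf} A. A. Svidzinsky and A. L. Fetter, Phys. Rev. Lett. {\bf 84}, 5919
(2000); A. L. Fetter and J.-k. Kim, cond-mat/0110102.
\bibitem{djm} M. del Pino, R. Juneman, and M. Musso, arXiv:2507.18590.
\bibitem{neishtadt} A. I. Neishtadt, J. Appl. Math. Mech. {\bf 48}, 133 (1984).
\bibitem{bgg} G. Benettin, L. Galgani, and A. Giorgilli, Commun. Math. Phys.
{\bf 121}, 557 (1989).
\bibitem{nenciu} G. Nenciu, Commun. Math. Phys. {\bf 152}, 479 (1993).
\bibitem{kw} K. U. Kristiansen and C. Wulff, J. Differ. Equations {\bf 261}, 56
(2016); arXiv:1208.4219.
\bibitem{burby} J. W. Burby and E. Hirvijoki, J. Math. Phys. {\bf 62}, 093506
(2021); arXiv:2104.02190.
\bibitem{ks} G. Karali and C. Sourdis, Arch. Ration. Mech. Anal. {\bf 217}, 439
(2015); arXiv:1205.5997.
\bibitem{lm} L. Lassoued and P. Mironescu, J. Anal. Math. {\bf 77}, 1 (1999).
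\bibitem{bm} D. Bresch and G. M\'etivier, Nonlinearity {\bf 19}, 591 (2006);
math/0611425.
\bibitem{gerard} P. G\'erard, Ann. Inst. H. Poincar\'e C {\bf 23}, 765 (2006).
\bibitem{gps} P. Gravejat, E. Pacherie, and D. Smets, Proc. London Math. Soc.
{\bf 125}, 1015 (2022); arXiv:2106.02511.
\bibitem{dfk} M. del Pino, P. Felmer, and M. Kowalczyk, Int. Math. Res. Not.
{\bf 2004}, 1511 (2004).
\bibitem{ct} J. M. Combes and L. Thomas, Commun. Math. Phys. {\bf 34}, 251
(1973).
\bibitem{cazenave} T. Cazenave, {\it Semilinear Schr\"odinger Equations}
(American Mathematical Society, Providence, 2003), Secs.~2.7 and 9.2.
\end{thebibliography}

\end{document}
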